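\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\rd}{\partial}
\newcommand{\vh}{\hat p}
\newcommand{\vm}{v_{\mathrm M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sI}{\mathsf I}
\newcommand{\sS}{\mathsf S}
\newcommand{\bpsi}{\bar\psi}
\DeclareMathOperator{\Var}{Var}

\title[The Vlasov--Maxwell--Boltzmann system for fermions]
{Global regularity for the relativistic Vlasov--Maxwell--Boltzmann system for fermions}
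\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Whether solutions of the Vlasov--Maxwell--Boltzmann system with large initial data remain smooth is a longstanding question. Without collisions, global regularity was obtained very recently by OpenAI \cite{OAI}. We prove that the three-dimensional relativistic Vlasov--Maxwell--Boltzmann system with Fermi--Dirac statistics and very soft cutoff potentials has a unique global smooth solution, \emph{with no smallness or symmetry assumption on the data}. For classical and Bose--Einstein statistics, we show that a solution remains smooth as long as the particle density remains bounded.
\end{abstract}

\maketitle

\section{Introduction}

We study a relativistic plasma whose particles interact through their own electromagnetic field and through binary collisions. The unknowns are the particle density $f(t,x,p)\geq0$ and the field $F=(E,B)(t,x)$, where $x,p\in\R^3$. They solve the relativistic Vlasov--Maxwell--Boltzmann system
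\begin{gather}
\rd_tf+\vh\cdot\nabla_xf+(E+\vh\times B)\cdot\nabla_pf=Q(f),\label{vlasov}\\
\rd_tE=\nabla_x\times B-j,\qquad \rd_tB=-\nabla_x\times E,\label{maxwell}\\
\nabla_x\cdot E=\rho-\bar\rho,\qquad\nabla_x\cdot B=0.\label{constraints}
\end{gather}
Here $\bar\rho\geq0$ is a constant background charge, which may vanish, and
\[
p_0=\sqrt{1+|p|^2},\qquad \vh=\frac p{p_0},\qquad \rho=4\pi\int_{\R^3}f\,dp,\qquad j=4\pi\int_{\R^3}\vh f\,dp .
\]
We write $K=E+\vh\times B$ for the Lorentz force. A \emph{characteristic} is a solution $(X(t),V(t))$ of $X'=\hat V$, $V'=K(t,X,V)$.

The collision operator is $Q=Q^+-Q^-$, with
\begin{equation}\label{Q.def}
\begin{split}
Q^+(f)&=\int_{\R^3}\int_{\Sp^2}\vm\,\sigma(g,\vartheta)\,f(p')f(q')\,(1+\epsilon f(p))(1+\epsilon f(q))\,d\omega\,dq,\\
Q^-(f)&=\int_{\R^3}\int_{\Sp^2}\vm\,\sigma(g,\vartheta)\,f(p)f(q)\,(1+\epsilon f(p'))(1+\epsilon f(q'))\,d\omega\,dq.
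\end{split}
\end{equation}
The parameter $\epsilon$ is $-1$ for fermions, $0$ for classical particles and $+1$ for bosons. The relative momentum and the M\o ller velocity are
\[
g=\sqrt{2(p_0q_0-p\cdot q-1)},\qquad \vm=\frac{g\sqrt{g^2+4}}{p_0q_0}.
\]
The outgoing momenta satisfy $p'+q'=p+q$ and $p_0'+q_0'=p_0+q_0$. In the center-of-momentum frame, $\omega$ is the direction of $p'$ and $\vartheta$ is the scattering angle. We assume that the cross-section is measurable and that
\begin{equation}\label{sigma}
0\leq\sigma(g,\vartheta)\leq\sigma_0(\vartheta)\big(g^{-b_0}\one_{g\leq1}+g^{-b}\one_{g>1}\big),\qquad b_0<4,\quad b>3,
\end{equation}
where $\int_0^\pi\sigma_0(\vartheta)\sin\vartheta\,d\vartheta<\infty$. The main examples are the soft potentials $\sigma=g^{-b}\sigma_0(\vartheta)$ of \cite{DE,Strain} with $3<b<4$. They are the relativistic counterparts of the cutoff kernels $|v-v_*|^\gamma$ with $-3<\gamma<-2$, the range adjacent to the Coulomb exponent. For these kernels $\vm\sigma$ is not integrable in $q$.

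When $Q=0$, Glassey--Strauss \cite{GS86} showed that a solution can be continued as long as its momentum support is bounded. Luk--Strain \cite{LS} showed that it is enough to bound the projection of the support to a plane. The global problem which motivated these criteria has now been solved.

\begin{theorem}[OpenAI \cite{OAI}]\label{OAI.theorem}
Let $Q=0$ and $\bar\rho=0$. Suppose that $0\leq f_0\in C_c^\infty(\R^6)$, that $E_0,B_0\in L^2$ have bounded derivatives of all orders, and that \eqref{constraints} holds. Then there is a unique global classical solution. It is smooth, and its momentum support is bounded on finite time intervals.
\end{theorem}

With collisions, the scheme behind Theorem \ref{OAI.theorem} fails in three places. The momentum support is in general unbounded at all positive times. The density is not constant along characteristics, and collisions act as a source of radiation. Finally, the Glassey--Strauss estimate for $\nabla F$, on which the continuation criteria rest, no longer closes. In this paper we overcome these difficulties. We use the norms
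\[
\|f\|_k=\sup_{x,p}p_0^k|f|,\qquad\|f\|_{m,k}=\sum_{|\alpha|\leq m}\|\rd^\alpha_{x,p}f\|_k,\qquad\|F\|_{C^m}=\sum_{|\alpha|\leq m}\sup_x|\rd_x^\alpha F|.
\]

\begin{definition}
Smooth data $(f_0,F_0)$ are \emph{admissible} if $\|f_0\|_{m,k}$ and $\|F_0\|_{C^m}$ are finite for all $m,k$, the constraints \eqref{constraints} hold, $f_0\geq0$, and $f_0\leq1$ in the case $\epsilon=-1$. A \emph{regular solution} on $[0,T)$ is a smooth solution of \eqref{vlasov}--\eqref{constraints} which is admissible at each time, and for which each of these norms is bounded on compact subintervals.
\end{definition}

\begin{theorem}\label{main.theorem.0}
Let $\epsilon=-1$ and assume \eqref{sigma}. For all admissible initial data, the system \eqref{vlasov}--\eqref{constraints} has a unique regular solution on $[0,\infty)$.
\end{theorem}

\begin{remark}
No decay in $x$ is required. The theorem therefore covers localized plasmas in $\R^3$, periodic plasmas, and arbitrarily large perturbations of a Fermi--Dirac equilibrium with a neutralizing background.
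\end{remark}

The exclusion principle enters only through the bound $f\leq1$. Thus Theorem \ref{main.theorem.0} follows from a continuation criterion which holds for all three statistics.

\begin{theorem}\label{main.theorem}
Let $\epsilon\in\{-1,0,1\}$ and assume \eqref{sigma}. Admissible data generate a unique regular solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then
\[
\sup_{t<T_*}\|f(t)\|_{L^\infty_{x,p}}=\infty .
\]
\end{theorem}

\begin{remark}
For $\epsilon=0$ and $\epsilon=1$ we do not prove that $f$ stays bounded. The condition $b>3$ is essential to our argument. It excludes hard potentials, and also the $g^{-2}$ high-energy behavior of the M\o ller cross-section. We treat neither non-cutoff kernels nor the behavior as $t\to\infty$.
\end{remark}

\subsection{Some previous results}

For the collisionless system, global weak solutions are due to DiPerna--Lions \cite{DL}. The criterion of \cite{GS86} was reproved in \cite{KS,BGP}, and further criteria were found in \cite{Pallard,LS,LS2,Patel}. Before Theorem \ref{OAI.theorem}, global regularity for arbitrary large data was known only under symmetry assumptions, for instance in two and one-half dimensions \cite{GS2.5D} and in cylindrical symmetry \cite{Wang}.

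For the Vlasov--Maxwell--Boltzmann system, global smooth solutions near a Maxwellian were constructed by Guo \cite{Guo}, and in the relativistic case by Guo--Strain \cite{GuoStrain}. Cao--Li \cite{CaoLi} recently proved the stability of vacuum for the relativistic system. We are not aware of an earlier global regularity theorem for this system in three dimensions without a smallness or symmetry assumption. For large data even weak solutions present serious difficulties; see \cite{JM}.

In the absence of fields, Dolbeault \cite{Dolbeault} used the exclusion principle to obtain global existence and uniqueness for the Newtonian Boltzmann--Fermi--Dirac equation with an integrable kernel. Weak solutions for other kernels are studied in \cite{Lions,Lu}. The relativistic quantum equation near equilibrium is treated in \cite{BJY}. Golding--Henderson \cite{GH} recently obtained global smooth solutions of the inhomogeneous Landau--Fermi--Dirac equation.

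\subsection{Strategy of proof}

In place of the size of the momentum support we use a number $P$ such that $p_0^6f\leq P^6$. The goal is to show that $P$ needs a time $\gs1/\log P$ to double.

\subsubsection{The impulse along a characteristic}

We do not use Theorem \ref{OAI.theorem}, but we owe the following ideas to its proof \cite{OAI}. One estimates the signed integral of the force on a \emph{receiver} particle. When a \emph{source} particle is aimed almost exactly at the receiver, its contribution is a total derivative up to milder terms; see \eqref{signed}. The time for which a source stays near the receiver is controlled by counting changes of direction, in the spirit of Pfaffelmoser \cite{Pfaffelmoser}. One concludes by summing doubling times. As in \cite{LS}, the most singular kernels are paired with the field components controlled by the flux through light cones.

We implement these ideas with a different bootstrap quantity: the variation of the momentum, with increments below roughly $p_0^{1/3}$ discarded. It counts the changes of direction at all relevant angles at once. It also allows us to freeze the velocity of the receiver on short windows. Hence the acceleration of the receiver, which is the most delicate error term in \cite{OAI}, never appears. The estimate holds for every characteristic, whatever the value of $f$ on it.

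\subsubsection{The effect of collisions}

Pointwise, the collision frequency of a slow particle may be as large as $P^{3-b/2}$. On average the situation is much better. If $f$ is bounded, the energy bound implies that particles of energy $\lambda$ are created at a rate $\ls\lambda^{2-b}$, independently of $P$. For $b>3$ this is less than the number $\lambda^{-1}$ of such particles which the energy allows in any case. Interpolating the two bounds controls the radiation caused by collisions.

\subsubsection{Estimates for derivatives}

The contribution of $Q$ to $\nabla F$ is linear in $\nabla f$, where \cite{GS86} needs a logarithm. We avoid estimating it pointwise. Along any characteristic, it is the time derivative of a controlled quantity, up to a controlled error. It can therefore be removed from the linearized flow. Related gains along trajectories appear in \cite{KS,JM,CI}.

\subsection{Outline of the paper}

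Section \ref{sec.cons} contains the conservation laws and the bounds for $Q$. In Section \ref{sec.GS} we decompose the field and the impulse. Section \ref{sec.local} reduces Theorem \ref{main.theorem} to a bound for $\|f\|_6$. In Section \ref{sec.density} we set up the bootstrap and estimate the particle density on light cones. These estimates are applied to the fields in Section \ref{sec.fields}, and the proof is completed in Section \ref{sec.conclusion}.

Throughout, we work on a time interval contained in a fixed $[0,T]$. Constants in $\ls$ and $\approx$ may depend on $T$, $\sigma$, the initial data and the orders of the norms. Decreasing $b$ weakens \eqref{sigma}, so we assume $3<b<\frac{10}3$.

\section{Conservation laws and the collision operator}\label{sec.cons}

We use two standard facts \cite{dG,Strain,BJY}. The measure $\vm\sigma\,d\omega\,dq\,dp$ is invariant under the exchange of the two particles and under the exchange of incoming and outgoing momenta. The measure $p_0\vm\sigma\,d\omega\,dq$ is Lorentz invariant. The first fact gives
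\[
\int Q(f)\,dp=\int p_0Q(f)\,dp=0 .
\]

Let $C_{t,x}$ be the backward light cone with vertex $(t,x)$. We parametrize it by $y$ with $|x-y|\leq t$, and set
\[
r=|x-y|,\quad s=t-r,\quad n=\frac{x-y}r,\quad d=1-n\cdot\vh,\quad G=|E+n\times B|+|n\cdot B| .
\]
In an integral over $C_{t,x}$, the functions $f$, $F$ and $Q$ are evaluated at $(s,y)$.

\begin{proposition}\label{cons.law}
For a regular solution and a fixed $R$, uniformly in $(t,x)$,
\begin{gather}
\int_{|y-x|\leq R}\Big(|F|^2+\int p_0f\,dp\Big)(t,y)\,dy\ls1,\label{energy}\\
\int_{C_{t,x}}\Big(G^2+\int p_0\,d\,f\,dp\Big)dy\ls1.\label{flux}
\end{gather}
\end{proposition}

\begin{proof}
The energy density $\frac12|F|^2+4\pi\int p_0f\,dp$ is locally conserved, with current $E\times B+4\pi\int pf\,dp$. Its flux through a backward cone has density
\[
\tfrac12|E+n\times B|^2+\tfrac12|n\cdot B|^2+4\pi\int p_0\,d\,f\,dp\geq0 .
\]
Integrate over a solid cone, truncated at time $t$ in the case of \eqref{energy}. The initial energy in any ball of radius $R+T$ is $\ls1$.
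\end{proof}

Next we estimate $Q$. Let $\Gamma(p,q)=\int_{\Sp^2}\vm\sigma\,d\omega$.

\begin{lemma}\label{Gamma.lemma}
For $R\geq1$ we have $\int_{q_0\leq R}\Gamma(p,q)\,dq\ls R^{3-b/2}p_0^{-b/2}$.
\end{lemma}

\begin{proof}
If $g\leq1$, then $q_0\approx p_0$ and $\Gamma\ls g^{1-b_0}/(p_0q_0)$. The measure $dq/q_0$ is Lorentz invariant, and $g\approx|q|$ in the rest frame of $p$. Since $b_0<4$, this region contributes $\ls p_0^{-1}\leq p_0^{3-b}$. It is empty unless $R\gs p_0$.

If $g>1$, let $\alpha$ be the angle between $p$ and $q$. Then $g^2\approx p_0q_0-p\cdot q\gs p_0q_0\alpha^2$, so
\[
\Gamma\ls\frac{g^{2-b}}{p_0q_0}\ls(p_0q_0)^{-b/2}\alpha^{2-b}.
\]
The factor $\alpha^{2-b}$ is integrable on the sphere because $b<4$.
\end{proof}

\begin{proposition}\label{Q.prop.1}
For $k\geq2$ and functions $f,h$ of either sign,
\begin{align}
\|Q(f)\|_k&\ls(1+\|f\|_0)^2\|f\|_k,\label{Q0}\\
\|Q(f)-Q(h)\|_k&\ls(1+\|f\|_k+\|h\|_k)^2\|f-h\|_k.\label{QL}
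\end{align}
For $m\geq1$ and $k\geq m+2$,
\begin{equation}\label{Qm}
\|Q(f)\|_{m,k+b-3}\ls(1+\|f\|_{m-1,k})^2\|f\|_{m,k}.
\end{equation}
\end{proposition}

\begin{proof}
The quartic terms in $Q$ cancel. Each remaining monomial has two or three factors, and it contains either $f(p)f(q)$ or $f(p')f(q')$. One of its factors is therefore evaluated at an energy $\geq\frac12(p_0+q_0)$, and we put the weight on that factor. By Lemma \ref{Gamma.lemma},
\begin{equation}\label{Gamma.weight}
\int\Gamma(p,q)(p_0+q_0)^{-l}\,dq\ls p_0^{3-b-l},\qquad l\geq2.
\end{equation}
This gives \eqref{Q0} and \eqref{QL}.

Derivatives in $x$ obey the Leibniz rule. By Lorentz invariance, the boosts $\Omega_i=p_0\rd_{p_i}$ obey the Leibniz rule when they act on $p_0$ times any of these multilinear terms (compare \cite{CaoLi}). Moreover
\[
|\Omega^\beta h|\ls p_0^{|\beta|}\sum_{|\beta'|\leq|\beta|}|\rd_p^{\beta'}h|,\qquad|\rd_p^\beta h|\ls p_0^{-|\beta|}\sum_{|\beta'|\leq|\beta|}|\Omega^{\beta'}h|.
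\]
All four energies in a collision are at most $p_0+q_0$. Thus $\rd_p^\beta$ costs a factor $(p_0+q_0)^{|\beta|}p_0^{-|\beta|}$ under the integral, and \eqref{Gamma.weight} applies with $l=k-|\beta|$. At most one factor carries $m$ derivatives, so \eqref{Qm} follows.
\end{proof}

For $P\geq1$ we define
\begin{equation}\label{W.def}
W(\lambda)=\min\{1,(P/\lambda)^6\}.
\end{equation}

\begin{proposition}\label{Q.prop.2}
Suppose that $0\leq f\ls W(p_0)$ and $1+\epsilon f\geq0$. Then
\begin{gather}
Q^\pm(f)\ls\max\{p_0,P\}^{3-b/2}\,p_0^{-b/2}\,W(p_0),\label{Q.point}\\
\int_{p_0\geq\lambda}(Q^++Q^-)(f)\,dp\ls\lambda^{2-b}\int p_0f\,dp\qquad\text{for all }\lambda>0.\label{Q.L1}
\end{gather}
\end{proposition}

\begin{proof}
As in the previous proof, $Q^\pm\ls\int\Gamma\,W(p_0+q_0)\,dq$. We obtain \eqref{Q.point} by applying Lemma \ref{Gamma.lemma} with $R=2^i\max\{p_0,P\}$ and summing over $i\geq0$. By the symmetries of the collision measure, the left side of \eqref{Q.L1} is
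\[
\ls\iint_{q_0\leq p_0,\ p_0\geq\lambda/2}\Gamma(p,q)f(p)f(q)\,dq\,dp\ls\int_{p_0\geq\lambda/2}p_0^{3-b}f(p)\,dp .
\]
Here we used $f(q)\ls1$ and Lemma \ref{Gamma.lemma} with $R=p_0$.
\end{proof}

\section{Decomposition of the electromagnetic fields}\label{sec.GS}

We set $\tilde p=(\vh,p_0^{-1})\in\Sp^3$ and $\tilde n=(n,0)$. Then
\begin{equation}\label{tilde}
|\nabla_p\tilde p|\leq p_0^{-1},\qquad 2d=|\tilde n-\tilde p|^2=|n-\vh|^2+p_0^{-2}.
\end{equation}
Define $\theta=\sqrt d$ and $\zeta=(n-\vh)/d$. Thus $\theta\gs p_0^{-1}$, $n\cdot\zeta=1$ and $|\zeta|\ls\theta^{-1}$.

\begin{proposition}[Glassey--Strauss]\label{GS.prop}
A regular solution satisfies
\begin{equation}\label{GS.formula}
F(t,x)=F^0(t,x)+\int_{C_{t,x}}\int(\cE,n\times\cE)\,dp\,dy,\qquad
\cE=\frac{\zeta f}{p_0^2\,d\,r^2}+\frac{(K\cdot\nabla_p\zeta)f+\zeta Q}{r}.
\end{equation}
Here $F^0$ depends only on the data, and $\|F^0(t)\|_{C^m}\ls\|F_0\|_{C^{m+1}}+\|f_0\|_{m,6}$.
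\end{proposition}

\begin{proof}
The fields solve $\Box E=-\nabla\rho-\rd_tj$ and $\Box B=\nabla\times j$. Theorem 3 of \cite{GS86} gives \eqref{GS.formula} with the last numerator replaced by $\zeta(\rd_t+\vh\cdot\nabla_x)f$. Its proof is an integration by parts on the cone, and it applies to any smooth $f$ decaying rapidly in $p$. The term $F^0$ consists of a free wave and an integral of $f_0$ over the sphere $r=t$. Now insert $(\rd_t+\vh\cdot\nabla_x)f=-\nabla_p\cdot(Kf)+Q$ and integrate by parts in $p$.
\end{proof}

Fix a characteristic $(X(t),V(t))$, the receiver, and take $x=X(t)$. Let
\[
a=\hat V(t),\qquad D=1-n\cdot a,\qquad\phi=\sqrt D,\qquad\beta=\frac{a-n}D,\qquad e=1-a\cdot\vh .
\]
As in \eqref{tilde}, $2D=|\tilde n-\tilde V|^2$, so $|\beta|\ls\phi^{-1}$. Put
\begin{equation}\label{M.def}
M=\frac{\zeta+a\times(n\times\zeta)}D=\zeta+n\Big(\frac1D+\beta\cdot\zeta\Big)=\frac1d\Big(\frac{e\,n}D-\vh\Big).
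\end{equation}
By \eqref{GS.formula}, the force on the receiver is $V'(t)=O(1)+\int_{C_{t,X(t)}}\int\cK\,dp\,dy$, where
\begin{equation}\label{K.def}
\cK=D\Big(\frac{Mf}{p_0^2\,d\,r^2}+\frac{(K\cdot\nabla_pM)f+MQ}r\Big).
\end{equation}
We measure all terms against the three kernels
\[
\cK_1=\frac{\max\{\theta,\phi\}}\theta\,\frac f{r^2},\qquad
\cK_2=\frac{\phi\,(G+\theta^2|B|)\,f}{p_0\,\theta^2\,r},\qquad
\cK_3=\frac{|Q|}{\theta\,r}.
\]
The next lemma refines the bounds of \cite[Section 3]{LS} in the same way as \cite{OAI}.

\begin{lemma}\label{kernel.lemma}
We have $|\cK|\ls(p_0\theta)^{-2}\cK_1+\cK_2+\cK_3$, and
\begin{equation}\label{acc}
|K\cdot\nabla_p\theta|+\theta^2|K\cdot\nabla_p\zeta|\ls\frac{G+\theta^2|B|}{p_0}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\vh-n=-d\,n+\vh^\perp$, with $\vh^\perp\perp n$ and $|\vh^\perp|\ls\theta$. Since $K=E+n\times B+(\vh-n)\times B$, we get
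\[
K=\alpha n+O(G+\theta^2|B|),\qquad|\alpha|\ls\theta|B| .
\]
Next, $K\cdot\nabla_p\vh=(K-(\vh\cdot K)\vh)/p_0$ and $|n-(\vh\cdot n)\vh|\ls\theta$. Also $|K\cdot\nabla_pp_0^{-1}|\ls\theta|K|/p_0$. Hence $|K\cdot\nabla_p\tilde p|\ls(G+\theta^2|B|)/p_0$, and \eqref{acc} follows from \eqref{tilde}. Finally, \eqref{M.def} gives $D|M|\ls\max\{\theta,\phi\}/\theta$ and $D|K\cdot\nabla_pM|\ls\phi|K\cdot\nabla_p\zeta|$.
\end{proof}

\subsection{The signed identity}

We label the source characteristics $(Y(s),p(s))$ by their initial points $z\in\R^6$. The flow preserves Lebesgue measure, and $\frac{d}{ds}f=Q$ along it. A source meets $C_{t,X(t)}$ if and only if $|X(t)-Y(0)|\leq t$. It then does so at a unique time $s=s(t)$. The derivative of the map $(y,p)\mapsto z$ on the cone is a rank-one perturbation of the derivative at fixed time. Its determinant is $1-n\cdot\vh$, so that (as in \cite{Laz,OAI})
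\begin{equation}\label{labels}
dz=d\cdot dy\,dp .
\end{equation}
The sources whose trajectory meets that of the receiver form a null set, which we discard. For a fixed source, let $R=X(t)-Y(s)=rn$. Differentiating $|R|=t-s$ in $t$ gives
\begin{equation}\label{dots}
\dot s=\frac Dd,\qquad\dot r=1-\frac Dd,\qquad\dot R=a-\frac Dd\,\vh .
\end{equation}
Let $\fD$ denote the $t$-derivative for a fixed source, acting on $f$, $p$, $r$ and $n$, but not on $a$. The following is the cancellation found in \cite{OAI}, with $f$ now varying along the source.

\begin{lemma}
We have
\begin{equation}\label{signed}
\frac\cK d=\fD\Big(\frac{fM}r\Big)-\frac{e\,f}{r^2\,d\,D}\Big(a-\frac n{V_0^2D}\Big).
\end{equation}
\end{lemma}

\begin{proof}
When $\fD$ falls on $f$ or $p$, it produces the last two terms of \eqref{K.def}, divided by $d$. For the remaining terms hold $\vh$ fixed, and write
\[
\frac Mr=\frac1{rd}\Big(\frac{eR}{rD}-\vh\Big),\qquad rd=r-R\cdot\vh,\qquad rD=r-R\cdot a .
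\]
By \eqref{dots}, the derivative of $rd$ is $e-D/(d\,p_0^2)$, and that of $rD$ is $V_0^{-2}-eD/d$. Therefore the derivative of $M/r$ is
\[
\frac{DM}{p_0^2d^2r^2}-\frac{eM}{d\,r^2}+\frac e{r^2dD}\Big(a-\frac n{V_0^2D}\Big)+\frac e{d\,r^2}\cdot\frac1d\Big(\frac{e\,n}D-\vh\Big).
\]
The second and fourth terms cancel by \eqref{M.def}.
\end{proof}

We apply \eqref{signed} where $\theta\ll\phi$, with the velocity of the receiver frozen.

\begin{proposition}\label{impulse.prop}
Let $0<\kappa,\eta\leq\frac1{100}$. Suppose that $|\tilde V(t)-\tilde V(t')|\leq\eta$ for $t\in[t',t'']$, and let $\phi'=(1-n\cdot a(t'))^{1/2}$. Then
\[
V(t'')-V(t')=\cA(t'')-\cA(t')+\int_{t'}^{t''}\mathcal R(t)\,dt,
\]
where, uniformly in $\kappa$, $\eta$ and the receiver,
\begin{align}
|\cA(t)|&\ls\int_{C_{t,X(t)}}\int\one_{\theta\leq2\kappa\phi'}\,\frac\theta{\phi'}\,\frac fr\,dp\,dy,\label{A.bound}\\
|\mathcal R(t)|&\ls1+\int_{C_{t,X(t)}}\int\big(c_1\cK_1+c_2\cK_2+c_3(\cK_1+\cK_2)+\cK_3\big)\,dp\,dy.\label{R.bound}
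\end{align}
The coefficients are
\[
c_1=\frac1{(p_0\theta)^2}+\one_{\theta\leq4\kappa\phi}\frac\theta{\kappa\phi},\qquad
c_2=\one_{\theta\geq\kappa\phi/2},\qquad
c_3=\one_{\theta\leq4\kappa\phi}\min\Big\{1,\frac\eta\phi\Big\}.
\]
\end{proposition}

\begin{proof}
Let $M',D',\beta'$ be defined with $a(t')$ in place of $a$. Take a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\chi=\chi_0\Big(\frac\theta{\kappa\phi'}\Big)\Big(1-\chi_0\Big(\frac{\phi'}{2\eta}\Big)\Big),\qquad\cA(t)=\int\frac{\chi fM'}r\,dz,
\]
the integral being over the sources which meet $C_{t,X(t)}$. Note that $|\phi-\phi'|\leq\eta$. On the support of $\chi$ we therefore have $\phi\approx\phi'\geq2\eta$ and $\theta\leq4\kappa\phi$. There \eqref{M.def} and \eqref{dots} give
\begin{equation}\label{on.chi}
|M'|\ls\frac1{\theta\phi},\qquad\dot s\ls\frac{\phi^2}{\theta^2},\qquad\frac{|\dot r|}r+\frac{|\dot n|}\theta\ls\frac{\phi^2}{\theta^2r}.
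\end{equation}
The first bound and \eqref{labels} prove \eqref{A.bound}. By \eqref{signed},
\begin{multline}\label{split}
\cK=d\cdot\fD\Big(\frac{\chi fM'}r\Big)+(1-\chi)\cK-\chi\frac{ef}{r^2D}\Big(a-\frac n{V_0^2D}\Big)\\
-d\,(\fD\chi)\frac{fM'}r+\chi\,d\cdot\fD\Big(\frac{f(M-M')}r\Big).
\end{multline}
For a regular solution all these terms are absolutely integrable. We treat them in order.

The first term does not involve $a(t)$ under $\fD$, so it is a true time derivative for each source. Its integral is $\cA(t'')-\cA(t')$, minus the entry values of the sources which enter the cone through $s=0$. These sources start at $X(t)-tn$, and the Jacobian of $(t,n)\mapsto X(t)-tn$ is $t^2D$. By \eqref{on.chi}, their contribution to $\mathcal R$ is $\ls t\sup_x\int p_0f_0\,dp\ls1$.

Where $\chi\neq1$ or $\fD\chi\neq0$, either $\theta\geq\kappa\phi/2$ or $\phi\leq5\eta$. Hence $c_2+c_3\gs1$ there, and Lemma \ref{kernel.lemma} handles the second term.

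On the support of $\chi$ we have $e=\frac12|\tilde V-\tilde p|^2+(V_0p_0)^{-1}\ls D$, and also $V_0^2D\geq\frac12$. So the third term is $\ls\chi f/r^2\ls c_1\cK_1$.

By \eqref{acc} and \eqref{on.chi},
\[
|\fD\chi|\ls\frac{\phi^2}{\theta^2}\Big(\frac1r+\frac{G+\theta^2|B|}{p_0\theta}\Big).
\]
Thus the fourth term is $\ls\cK_1+\cK_2$. It is supported where $\theta\leq4\kappa\phi$, and where either $c_1,c_2\gs1$ or $c_3\gs1$.

For the last term, we have
\[
M-M'=n\big((\beta-\beta')\cdot\zeta+D^{-1}-D'^{-1}\big).
\]
On the support of $\chi$, $|\beta-\beta'|\ls\eta\phi^{-2}$ and $|D^{-1}-D'^{-1}|\ls\eta\phi^{-3}$. A derivative in $n$ costs a factor $\phi^{-1}$ in these two bounds, and $|\nabla_n\zeta|\ls\theta^{-2}$. Consequently
\[
|M-M'|+\theta|\nabla_n(M-M')|\ls\frac\eta\phi\cdot\frac1{\theta\phi},\qquad
|K\cdot\nabla_p(M-M')|\ls\frac\eta{\phi^2}|K\cdot\nabla_p\zeta| .
\]
By \eqref{acc} and \eqref{on.chi}, the last term is $\ls\chi\frac\eta\phi(\cK_1+\cK_2+\cK_3)$. This proves \eqref{R.bound}.
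\end{proof}

\section{Local theory and a weighted continuation criterion}\label{sec.local}

\begin{proposition}\label{local.prop}
Admissible data generate a unique regular solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|F\|_{C^1}+\|f\|_{1,6}$ is unbounded on $[0,T_*)$.
\end{proposition}

\begin{proof}
Suppose that $f$ solves \eqref{vlasov} with a given field $\bar F$, and with a given right side $h$ satisfying $\int h\,dp=0$. Let $F$ solve \eqref{maxwell}--\eqref{constraints} with the charge and current of $f$. Differentiating the equation for $f$ and integrating along characteristics, we get
\begin{equation}\label{lin.f}
\|f(t)\|_{m,k}\ls1+\int_0^t\Big(\|h\|_{m,k}+(1+\|\bar F\|_{C^0})\|f\|_{m,k}+\sum_{i=1}^m\|\bar F\|_{C^i}\|f\|_{m+1-i,k}\Big)ds .
\end{equation}
Formula \eqref{GS.formula} holds with $Q$ replaced by $h$, and with $K$ computed from $\bar F$. It commutes with $\rd_x$, and $|\zeta|+|\zeta|/(p_0^2d)+|\nabla_p\zeta|\ls p_0$. Hence
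\begin{equation}\label{lin.F}
\|F(t)\|_{C^m}\ls1+\int_0^t\Big(\|f\|_{m,6}+\|h\|_{m,6}+\sum_{i=0}^m\|\bar F\|_{C^i}\|f\|_{m-i,6}\Big)ds .
\end{equation}

Define $(f^{l+1},F^{l+1})$ by taking $\bar F=F^l$ and $h=Q(f^l)$, starting from the data. By \eqref{lin.f}, \eqref{lin.F} and Proposition \ref{Q.prop.1}, the norms $\|F^l\|_{C^1}+\|f^l\|_{1,6}$ are bounded on an interval whose length depends only on $\|F_0\|_{C^2}+\|f_0\|_{1,6}$. Now consider successively $m=0,1,2,\dots$, with all large $k$. At each stage the same inequalities are linear in the norms not yet controlled. So all norms are bounded on this interval, uniformly in $l$.

The same estimates and \eqref{QL} give
\[
\Delta_{l+1}(t)\ls\int_0^t(\Delta_l+\Delta_{l+1})\,ds,\qquad\Delta_l=\|f^l-f^{l-1}\|_6+\|F^l-F^{l-1}\|_{C^0}.
\]
The iterates therefore converge, in every norm by interpolation, to a smooth solution. The difference estimate also gives uniqueness.

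To check the sign conditions, let $\bar f=\max\{f,0\}$, truncated also at $1$ if $\epsilon=-1$. Then $Q(\bar f)\geq0$ where $f<0$. For fermions, $Q(\bar f)\leq0$ where $f>1$. Along characteristics, the derivative of $|f-\bar f|$ is thus at most $|Q(f)-Q(\bar f)|$. By \eqref{QL} and Gronwall's inequality, $f=\bar f$.

Finally, if $\|F\|_{C^1}+\|f\|_{1,6}$ is bounded on a finite interval $[0,T_*)$, the linear inequalities above bound all norms there. We can then restart the solution close to $T_*$ and pass beyond it.
\end{proof}

\begin{proposition}\label{criterion}
If $T_*<\infty$, then $\|f(t)\|_6$ is unbounded on $[0,T_*)$.
\end{proposition}

\begin{proof}
Suppose that $\|f\|_6\ls1$. By \eqref{lin.F} and \eqref{Q0} we have $\|F\|_{C^0}\ls1$. Then \eqref{lin.f} and \eqref{Q0} give $\|f\|_k+\|Q\|_k\ls1$ for every $k$. Let
\[
\Lambda(t)=\log\Big(3+\sup_{s\leq t}\|f(s)\|_{1,6}\Big).
\]

\emph{Step 1: a division identity.} We use the following identity, as in \cite{GS86,BGP}. Let $|v|<1$, $D_v=1-n\cdot v$ and $S_v=\rd_t+v\cdot\nabla_x$. For a function $h(t,x)$ put $\check h(r,n)=h(t-r,x-rn)$. Then, at the point $(t-r,x-rn)$,
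\begin{equation}\label{division}
\rd_ih=-\frac{n_i}{D_v}\big(S_vh+\rd_r\check h\big)-\frac1r\,\Xi_i\cdot\nabla_n\check h .
\end{equation}
Here $\Xi_i$ is the part of $e_i+n_iv/D_v$ tangent to $\Sp^2$. The tangential part of $v$ is $O(D_v^{1/2})$, so $|\Xi_i|+|\operatorname{div}_n\Xi_i|\ls D_v^{-1}$.

Write \eqref{GS.formula} as $F=F^0+F^T+F^S$, where $F^T$ contains the kernel $r^{-2}$. All kernels, and their derivatives in $n$ and $p$, are bounded by powers of $p_0$.

\emph{Step 2: the term $F^T$.} In polar coordinates, $\rd_iF^T$ is the integral in $dp\,dn\,dr$ of a kernel depending on $(n,p)$ against $\rd_if$. The region $r\leq r_0=e^{-\Lambda(t)}$ contributes $O(1)$. For $r\geq r_0$ use \eqref{division} with $v=\vh$, together with $S_{\vh}f=-\nabla_p\cdot(Kf)+Q$. Integrate by parts in $p$, $r$ and $n$. The only term which is not $O(1)$ is $O(\int_{r_0}^tdr/r)$. Thus $|\nabla F^T(t)|\ls\Lambda(t)$.

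\emph{Step 3: the term $F^S$.} We have
\[
F^S=\int_0^t\int_{\Sp^2}rH(t-r,x-rn,n)\,dn\,dr,
\]
where $H$ and its derivative in the last argument are bounded. Apply \eqref{division} with an arbitrary $v$, and integrate by parts in $r$ and $n$. We obtain
\[
\rd_iF^S=S_v\Phi_i+O\Big(\int_{\Sp^2}\frac{dn}{D_v}\Big),\qquad\Phi_i(t,x,v)=-\int_0^t\int_{\Sp^2}\frac{r\,n_iH}{D_v}\,dn\,dr .
\]
Now fix a characteristic. Since $F$ is bounded, $V_0(t)\approx w:=V_0(0)$. Let $\ell=1+\log w$ and $v=\hat V(t)$, so that $\int dn/D_v\ls\ell$. For fixed $n$, \eqref{tilde} gives $|\frac d{dt}D_v|\ls D_v^{1/2}/w\ls D_v$. Hence $S_v\Phi_i=\frac d{dt}\Phi_i(t,X,\hat V)+O(\ell)$ along the characteristic. Together with Step 2, this yields a matrix $\Psi(t)$ such that
\[
\nabla_xK(t,X(t),V(t))=\Psi'(t)+O(\ell\Lambda(t)),\qquad|\Psi|\ls\ell .
\]

\emph{Step 4: the linearized flow.} A variation $(\xi,\upsilon)$ of $(X,V)$ satisfies
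\[
\xi'=O(w^{-1})\upsilon,\qquad(\upsilon-\Psi\xi)'=O(\ell\Lambda)\xi+O(\ell/w)\upsilon .
\]
So the quantity $|\xi|+\ell^{-1}|\upsilon-\Psi\xi|$ changes at a relative rate $O(\Lambda)$. The Jacobian matrix of the flow from time $t$ back to time $s$ is therefore $\ls\ell\exp(C\int_s^t\Lambda)$.

Differentiate the identity $f(t)=f_0+\int_0^tQ\,ds$, which holds along characteristics. Since $\ell\ls w^{b-3}$, estimate \eqref{Qm} gives
\[
\|f(t)\|_{1,6}\ls e^{C\int_0^t\Lambda}+\int_0^te^{C\int_s^t\Lambda}\,\|f(s)\|_{1,6}\,ds .
\]
By Gronwall's inequality, $\|f(t)\|_{1,6}\ls\exp(C\int_0^t\Lambda)$. Thus $\Lambda(t)\ls1+\int_0^t\Lambda$, and $\Lambda$ is bounded. Finally \eqref{lin.F} bounds $\|F\|_{C^1}$, which contradicts Proposition \ref{local.prop}.
\end{proof}

\section{Main estimates for the particle density}\label{sec.density}

From now on we assume that $T_*\leq T$ and that
\begin{equation}\label{f.bounded}
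f\leq\bar f\quad\text{on }[0,T_*),\qquad\text{for a constant }\bar f\geq1 .
\end{equation}
Implicit constants may depend on $\bar f$. Fix $t_*<T_*$ and a number $P$ with $\|f(t)\|_6\leq P^6$ on $[0,t_*]$. Then $f\ls W(p_0)$, with $W$ as in \eqref{W.def}. Let $L=\log P$, and define
\begin{equation}\label{parameters}
\begin{gathered}
\kappa(w)=\min\Big\{\frac wP,\frac1L\Big\},\qquad\delta(w)=\Big(\frac{\kappa(w)}{C_2}\Big)^2,\\
Z(w)=C_1(wL)^{1/3},\qquad\eta(w)=\frac{Z(w)}w .
\end{gathered}
\end{equation}
We will choose $C_1\geq1$, then $C_2\geq1$, and then require $P\geq P_0$. Implicit constants may depend on $C_1$, except in Proposition \ref{A.prop}. They never depend on $C_2$, $P$, $t_*$ or the characteristic.

\begin{definition}
The \emph{truncated variation} of $V$ on an interval $J$ is
\[
\Var_Z(V;J)=\sup\sum_i\big(|V(t_{i+1})-V(t_i)|-Z\big)_+,
\]
where the supremum is over finite increasing sequences in $J$. A pair $(J,w)$ is \emph{adapted} to a characteristic if $J\subset[0,t_*]$ is a closed interval, $w\geq P^{1/2}$, $V_0=w$ at some point of $J$, and $|J|\leq\delta(w)$.
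\end{definition}

Our main a priori estimate is the following.

\begin{theorem}\label{apriori}
There are $C_1,C_2,P_0$ such that, if $P\geq P_0$, every characteristic and every pair $(J,w)$ adapted to it satisfy
\[
\Var_{Z(w)}(V;J)\leq\tfrac1{16}\min\{w,P/L\}.
\]
\end{theorem}

The proof is a bootstrap in the length of the interval. In this section and the next, we fix a receiver and an adapted pair $(J,w)$, and put $\tau=|J|$. We make the following assumption.
\begin{equation}\label{bootstrap}
\parbox{0.8\textwidth}{For every characteristic and every adapted pair $(J',w')$ with $|J'|\leq\tau$, we have $\Var_{Z(w')}(V;J')\leq w'/8$.}
\end{equation}
For large $P$ we have $Z(w')\leq w'/100$. So \eqref{bootstrap} implies that $\frac34w'\leq V_0\leq\frac54w'$ on $J'$. We abbreviate $\kappa=\kappa(w)$, $Z=Z(w)$ and $\eta=\eta(w)$. Note that
\begin{equation}\label{tau}
C_2\,\tau^{1/2}\leq\kappa\leq\Big(\frac wP\Big)^{2/3}L^{-1/3}.
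\end{equation}

\subsection{Dyadic decomposition}

We divide the set of $(t,y,p)$ with $t\in J$ and $y\in C_{t,X(t)}$ into \emph{bins} $\cB$. From now on $\lambda,h,\theta,\phi$ are dyadic numbers, and on a bin
\[
p_0\in[\lambda,2\lambda),\qquad r\in[h,2h),\qquad\sqrt d\in[\theta,2\theta),\qquad\sqrt D\in[\phi,2\phi).
\]
A fifth dyadic parameter $\psi\geq\psi_*$ measures the relative velocity. If $\lambda<P^{1/2}$, let $\psi_*=2$. Otherwise let $\psi_*$ be the least dyadic number above $C_*(\eta(w)+\eta(\lambda))$, where $C_*$ is a large absolute constant. There are two kinds of bins:
\begin{itemize}
\item \emph{stable} bins, with $\psi>\psi_*$, on which $\psi/2<|a-\vh|\leq\psi$;
\item \emph{unstable} bins, with $\psi=\psi_*$, on which $|a-\vh|\leq\psi_*$.
\end{itemize}
We write $W=W(\lambda)$ and
\[
\Theta=\max\{\theta,\phi\},\qquad\theta_-=\min\{\theta,\phi\},\qquad\bpsi=\min\{\psi,\Theta\},\qquad\mu=\min\{\theta,\bpsi\}.
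\]

\begin{lemma}\label{bins.lemma}
On a nonempty bin, $\lambda^{-1}\ls\theta\leq2$, $\phi\leq2$ and $|a-\vh|\ls\bpsi$. Either $\theta\approx\phi$ or $\bpsi\approx\Theta$. For fixed $\lambda,\theta,\phi$, the number of values of $\psi$ is $O(\log(2+\lambda\theta))$, and it is $O(1)$ unless $\theta\approx\phi$. Moreover $\sum_\psi\mu/\theta\ls1$.
\end{lemma}

\begin{proof}
By \eqref{tilde}, $|a-\vh|\ls\Theta$. Thus either $\psi=\psi_*$ or $\psi_*<\psi\ls\Theta$. Since $\psi_*\gs\lambda^{-1}+w^{-1}$, we also have $|\sqrt d-\sqrt D|\leq|\tilde p-\tilde V|\ls\psi$. Hence $\Theta\ls\psi$ unless $\theta\approx\phi$. All the assertions follow.
\end{proof}

We will use Pallard's change of variables \cite{Pallard}. For fixed $y$, the map $t\mapsto s=t-|X(t)-y|$ has derivative $D$. If $r<2h$, then $s$ stays in an interval of length $\tau+2h$, and $y$ stays in a ball $\mathbb B$ of radius $2T$. So for $U\geq0$,
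\begin{equation}\label{pallard}
\int_J\int_{C_{t,X(t)}}\one_{r\approx h,\ D\approx\phi^2}\;U\,dy\,dt\ls\frac{\tau+h}{\phi^2}\sup_s\int_{\mathbb B}U(s,y)\,dy .
\end{equation}

\subsection{The mass of a bin}

Define
\[
m=\int_\cB f\,dp\,dy\,dt,\qquad\mathcal V=W\lambda^3\bpsi^2\theta_-^2h^3\tau,\qquad N_\lambda=1+\tau\Big(\frac{C_2P}\lambda\Big)^2 .
\]

\begin{proposition}[Main estimate]\label{main.est}
On every bin, $\int\one_\cB f\,dp\ls W\lambda^3\mu^2$ and
\begin{equation}\label{m.basic}
m\ls\min\Big\{\mathcal V,\ \frac\tau{\lambda\theta^2},\ \frac{\tau+h}{\lambda\Theta^2}\Big\}.
\end{equation}
On a stable bin we have in addition
\begin{equation}\label{m.stable}
m\ls\frac{N_\lambda\,h}{\lambda\,\Theta\,\bpsi^2}.
\end{equation}
\end{proposition}

\begin{proof}
The set of $p$ with $p_0\approx\lambda$, and with $\vh$ within $\alpha$ of a given point, has measure $\ls\lambda^3\alpha^2$. This gives the first claim. On $\cB$, the velocity $\vh$ is within $O(\bpsi)$ of $a$, and $n$ is within $O(\theta_-)$ of $\vh$ or of $a$. Hence $m\ls\mathcal V$. The second bound in \eqref{m.basic} follows from \eqref{flux}. It implies the third if $\theta\geq\phi$. If $\theta<\phi$, the third follows from \eqref{pallard} and \eqref{energy}.

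Now let $\cB$ be stable, so that $\lambda\geq P^{1/2}$ and $\bpsi\approx\psi$. For $h\geq\tau$, \eqref{m.stable} follows from \eqref{m.basic}, since $\bpsi^2\ls\Theta$. Assume $h\leq\tau$. The source times $s$ then lie in an interval of length at most $3\tau$. Cut it into intervals $I$ of length at most $\min\{\tau,\delta(\lambda)\}$. The number of these is $\ls1+\tau/\delta(\lambda)\ls N_\lambda$, because $\tau C_2^2L^2\leq1$.

\emph{Step 1: the number of sources.} Fix $I$. Let $\mathcal Z$ be the set of sources which belong to $\cB$ at some time $s\in I$. By \eqref{bootstrap}, they have $p_0\approx\lambda$ throughout $I$. They also stay in a ball of radius $O(T)$. Along each source, $\sup_If$ is at most the value of $f$ at the start of $I$, plus $\int_IQ^+\,ds$. Since the flow preserves volume, \eqref{energy} and \eqref{Q.L1} give
\begin{equation}\label{births}
\int_{\mathcal Z}\sup_{s\in I}f(s,Y(s),p(s))\,dz\ls\lambda^{-1}+|I|\lambda^{2-b}\ls\lambda^{-1}.
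\end{equation}

\emph{Step 2: windows.} Cut $J$ each time $V$ has moved by $c\psi w$ from its value at the previous cut. Here $c$ is a small absolute constant, chosen so that $a$ oscillates by at most $\psi/8$ on each piece. If $C_*$ is large, then $c\psi w\geq2Z$. Each complete piece then contributes at least $c\psi w/2$ to the truncated variation. By \eqref{bootstrap} there are $O(\psi^{-1})$ pieces.

In the same way, for each source in $\mathcal Z$, we cut $I$ into $O(\psi^{-1})$ pieces on which $\vh$ oscillates by at most $\psi/8$. The function $s(t)$ is increasing. So the times $t\in J$ with $s(t)\in I$ split into $O(\psi^{-1})$ \emph{windows}, on each of which both $t$ and $s(t)$ stay in one piece.

\emph{Step 3: one window.} Suppose that the source belongs to $\cB$ at two times $t_1<t_2$ in the same window. Let $\bar a$ be the mean velocity of the receiver on $[t_1,t_2]$, and $\bar u$ that of the source on $[s_1,s_2]$. Then
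\[
r_2n_2-r_1n_1=(t_2-t_1)\bar a-(s_2-s_1)\bar u,\qquad r_2-r_1=(t_2-t_1)-(s_2-s_1).
\]
Eliminating $s_2-s_1$, we find
\[
(t_2-t_1)(\bar a-\bar u)=r_2(n_2-\bar u)-r_1(n_1-\bar u).
\]
We have $|\bar a-\bar u|\geq\psi/4$ and $|n_i-\bar u|\ls\Theta$. Therefore $t_2-t_1\ls h\Theta/\psi$, and then $s_2-s_1\ls h\Theta/\psi$ as well. By \eqref{dots}, $dt/d=ds/D$. Using the first form if $\theta\geq\phi$ and the second otherwise, we see that the integral of $\one_\cB\,dt/d$ over a window is $\ls h/(\Theta\psi)$.

By \eqref{labels}, $m=\iint\one_\cB f\,d^{-1}\,dt\,dz$. The three steps bound it by a multiple of $N_\lambda\cdot\lambda^{-1}\cdot\psi^{-1}\cdot h/(\Theta\psi)$, which is \eqref{m.stable}.
\end{proof}

It is convenient to introduce
\[
m^\flat=\min\Big\{\mathcal V,\frac\tau{\lambda\Theta^2}\Big\},\qquad m^\sharp_N=\min\Big\{\mathcal V,\frac{Nh}{\lambda\Theta^2}\Big\},\qquad N_*=\frac{N_\lambda\Theta}{\bpsi^2}\gs1 .
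\]
Proposition \ref{main.est} then gives two bounds, both valid on every bin:
\begin{equation}\label{m.two}
m\ls m^\sharp_1+m^\flat,\qquad\qquad m\ls m^\sharp_{N_*}+\one_{\psi=\psi_*}m^\flat .
\end{equation}

\section{Estimates for the electromagnetic fields}\label{sec.fields}

We now estimate the terms in Proposition \ref{impulse.prop}. Sums over $h$ are evaluated by
\begin{equation}\label{h.sum}
\sum_h\min\{A_1h^\alpha,A_2h^{-\gamma}\}\ls A_1^{\frac\gamma{\alpha+\gamma}}A_2^{\frac\alpha{\alpha+\gamma}},\qquad\alpha,\gamma>0 .
\end{equation}
The decay of $W$ makes all the sums over $\lambda\geq P$ below converge geometrically.

\begin{proposition}\label{A.prop}
The right side of \eqref{A.bound} is $\ls(wL)^{1/3}$, with a constant independent of $C_1$.
\end{proposition}

\begin{proof}
Fix $t$, and decompose dyadically according to $p_0\approx\lambda$, $\sqrt d\approx\theta$ and $\phi'\approx\phi$. Let $\mathsf e$ be the integral of $p_0\,d\,f$ over one such piece of the cone. By \eqref{flux}, $\sum\mathsf e\ls1$. The piece contributes
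\[
\ls\frac\theta\phi\sum_h\frac1h\min\Big\{W\lambda^3\theta^2\phi^2h^3,\frac{\mathsf e}{\lambda\theta^2}\Big\}\ls\Big(W\lambda\,\frac\theta\phi\Big)^{1/3}\mathsf e^{2/3}.
\]
Fix $\lambda$ and the ratio $\theta/\phi\ls\kappa$. There are $O(\log2\lambda)$ values of $\phi$, so H\"older's inequality gives $\sum_\phi\mathsf e^{2/3}\ls(\log2\lambda)^{1/3}$. Summing over the ratio and over $\lambda$, we obtain $(P\kappa L)^{1/3}\leq(wL)^{1/3}$.
\end{proof}

We now fix $C_1$ so large that $|\cA|\leq Z/16$ in Proposition \ref{impulse.prop}. Next we bound the field generated by collisions.

\begin{proposition}\label{K3.prop}
We have $\int_J\int_{C_{t,X(t)}}\int\cK_3\,dp\,dy\,dt\ls P\tau^{1/2}$.
\end{proposition}

\begin{proof}
Let $H(s,y)=\sup_n\int|Q|\,d^{-1/2}\,dp$. Let $q_\lambda$ be the right side of \eqref{Q.point} at $p_0=\lambda$. For any $\alpha>0$, splitting the integral at $\sqrt d=\alpha$ gives
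\[
\int_{p_0\approx\lambda}|Q|\,d^{-1/2}\,dp\ls q_\lambda\lambda^3\alpha+\frac1\alpha\int_{p_0\approx\lambda}|Q|\,dp .
\]
Optimize in $\alpha$, and use \eqref{Q.L1} and \eqref{energy}. Since $b<\frac{10}3$, we get
\[
\|H(s)\|_{L^2(\mathbb B)}\ls\sum_\lambda\big(q_\lambda\lambda^3\lambda^{2-b}\big)^{1/2}\ls P^{4-b},\qquad H\ls\sum_\lambda q_\lambda\lambda^3\ls P^3 .
\]
We must integrate $H/r$. The region $\phi\leq P^{-2}$ contributes $\ls\tau P^3P^{-4}$. For each of the $O(L)$ remaining values of $\phi$, the Cauchy--Schwarz inequality and \eqref{pallard} give the bound
\[
\sum_{h\leq T}\frac1h\big(\tau h^3\phi^2\big)^{1/2}\Big(\frac{\tau+h}{\phi^2}\Big)^{1/2}P^{4-b}\ls P^{4-b}\tau^{1/2}.
\]
Finally $P^{4-b}L\ls P$, because $b>3$.
\end{proof}

For the kernels $\cK_1$ and $\cK_2$ we define
\[
\sI(m)=\frac\Theta\theta\,\frac m{h^2},\qquad\qquad\sS(m)=\frac{\Theta\mu}{\theta^2}\,\frac{(W\lambda\tau m)^{1/2}}h .
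\]

\begin{proposition}\label{bin.prop}
On each bin, $\int_\cB\cK_1\ls\sI(m)$ and $\int_\cB\cK_2\ls\sS(m)+\mathsf T$, where the sum of $\mathsf T$ over all bins is $\ls P^{2/3}\tau^{1/2}$. Furthermore,
\begin{align}
\sum_h\sI(m^\sharp_N)&\ls W^{1/2}\lambda\,\bpsi\,\frac{\theta_-}\theta\,(N\tau)^{1/2},\label{I.sharp}\\
\sum_h\sS(m^\sharp_N)&\ls W^{1/2}\lambda\,\frac\mu\theta\Big(\frac{\bpsi\phi}\theta\Big)^{1/2}N^{1/4}\tau^{3/4},\label{S.sharp}\\
\sum_h(\sI+\sS)(m^\flat)&\ls\tau\,W^{1/2}\lambda^{5/3}\,\bpsi^{4/3}\Big(\theta_-^{1/3}+(\lambda\theta)^{-1/3}\Big(\frac{\theta_-}\theta\Big)^{2/3}\Big).\label{flat}
\end{align}
\end{proposition}

\begin{proof}
The bound for $\cK_1$ is immediate. For $\cK_2$, Proposition \ref{main.est} shows that the $L^2(dy\,dt)$ norm of $\int\one_\cB f\,dp$ is $\ls(W\lambda^3\mu^2m)^{1/2}$. On the projection of $\cB$ to $(t,y)$, the $L^2$ norm of $G$ is $\ls\tau^{1/2}$ by \eqref{flux}. That of $B$ is $\ls(\tau+h)^{1/2}/\phi$, by \eqref{pallard} and \eqref{energy}. Hence
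\[
\int_\cB\cK_2\ls\Big(\frac\phi{\theta^2}\tau^{1/2}+(\tau+h)^{1/2}\Big)\frac{\mu(W\lambda m)^{1/2}}h\ls\sS(m)+\mathsf T,\qquad\mathsf T=\mu\Big(\frac{W\lambda m}h\Big)^{1/2}.
\]
The first two bounds in \eqref{m.basic} give
\[
\sum_h\mathsf T\ls(W\tau)^{1/2}\sum_h\min\{\lambda^2\mu\bpsi\theta_-h,\ h^{-1/2}\}\ls(W\tau)^{1/2}(\lambda^2\mu\bpsi\theta_-)^{1/3}.
\]
The sum over $\psi$ is $\ls(W\tau)^{1/2}(\lambda^2\theta^2\phi)^{1/3}$. The remaining sums give $P^{2/3}\tau^{1/2}$.

Estimates \eqref{I.sharp} and \eqref{S.sharp} follow from \eqref{h.sum} and the identity $\Theta\theta_-=\theta\phi$. In the same way,
\begin{align*}
\sum_h\sI(m^\flat)&\ls\tau W^{1/2}\lambda^{5/3}\bpsi^{4/3}\,\theta_-^{4/3}\Theta^{1/3}\theta^{-1},\\
\sum_h\sS(m^\flat)&\ls\tau W^{1/2}\lambda^{4/3}\bpsi^{2/3}\,\mu\,\phi^{2/3}\theta^{-4/3}.
\end{align*}
To obtain \eqref{flat}, it remains to check that $\mu\phi^{2/3}\ls\bpsi^{2/3}\theta^{1/3}\theta_-^{2/3}$. If $\theta\approx\phi$, this holds because $\mu\leq\bpsi^{2/3}\theta^{1/3}$. Otherwise $\bpsi\approx\Theta$ by Lemma \ref{bins.lemma}, and the inequality reduces to $\mu\ls\theta$.
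\end{proof}

\begin{proposition}\label{sum.prop}
With the coefficients of Proposition \ref{impulse.prop},
\[
\int_J\int_{C_{t,X(t)}}\int\big(c_1\cK_1+c_2\cK_2+c_3(\cK_1+\cK_2)\big)\,dp\,dy\,dt\ls P\tau^{1/2}.
\]
\end{proposition}

\begin{proof}
The coefficients are bounded, so the terms $\mathsf T$ are acceptable. The functions $\sI$ and $\sS$ are increasing and subadditive in $m$. We use the second bound in \eqref{m.two} for $c_1$ and $c_2$, and the first for $c_3$. Bins with $\theta\ls\kappa\phi$ have $\theta\ll\phi$, since $\kappa\leq1/L$. For them Lemma \ref{bins.lemma} gives $\bpsi\approx\phi$, $\mu\approx\theta$, and $O(1)$ values of $\psi$.

\emph{The term $c_1\sI(m^\sharp_{N_*})$.} By \eqref{I.sharp}, the sum over $h$ is
\[
\ls c_1\,\frac{\theta_-}\theta\,\Theta^{1/2}\cdot W^{1/2}\lambda(N_\lambda\tau)^{1/2}.
\]
The first factor has a bounded sum over $\theta,\phi,\psi$. Indeed, for the part $(\lambda\theta)^{-2}$ of $c_1$ we use
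\[
\sum_\phi\frac{\theta_-}\theta\Theta^{1/2}\ls1,\qquad\sum_{\theta\gs1/\lambda}\frac{\log(2+\lambda\theta)}{(\lambda\theta)^2}\ls1 .
\]
For the other part we use $\sum_{\theta\ls\kappa\phi}\theta/(\kappa\phi)\ls1$ and $\sum_\phi\phi^{1/2}\ls1$. By \eqref{tau}, the total is
\[
\ls\sum_\lambda W^{1/2}\big(\lambda\tau^{1/2}+C_2P\tau\big)\ls P\tau^{1/2}+C_2P\tau L\ls P\tau^{1/2}.
\]

\emph{The term $c_2\sS(m^\sharp_{N_*})$.} By \eqref{S.sharp}, the sum over $h$ is
\[
\ls\one_{\phi\ls\theta/\kappa}\,\frac\mu\theta\Big(\frac\phi\theta\Big)^{1/2}\Theta^{1/4}\cdot W^{1/2}\lambda N_\lambda^{1/4}\tau^{3/4}.
\]
Sum first over $\psi$, then over $\Theta$ with the ratio $\phi/\theta$ fixed, and then over this ratio. The first factor yields $\kappa^{-1/2}$. By \eqref{tau}, the total is
\[
\ls\kappa^{-1/2}\big(P\tau^{3/4}+C_2^{1/2}P\tau\big)\ls P\tau^{1/2}.
\]

\emph{The term $(\sI+\sS)(m^\flat)$ on unstable bins.} Here $\bpsi\leq\psi_*$. The last bracket in \eqref{flat} has a sum $\ls\log2\lambda$ over $\theta$ and $\phi$. Recalling the definition of $\psi_*$, we obtain
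\[
\tau\sum_\lambda W^{1/2}\lambda^{5/3}\psi_*^{4/3}\log2\lambda\ls\tau L\big(P^{5/6}+P^{7/9}L^{4/9}+P^{5/3}\eta^{4/3}\big)\ls\tau\big(P+P^{5/3}\eta\big).
\]
The last step uses $\eta\ls L^{1/3}P^{-1/3}$, which holds because $w\geq P^{1/2}$. By \eqref{parameters} and \eqref{tau},
\begin{equation}\label{eta.bound}
\tau P^{5/3}\eta\ls P\tau^{1/2}\cdot\kappa\,L^{1/3}\Big(\frac Pw\Big)^{2/3}\leq P\tau^{1/2}.
\end{equation}

\emph{The term $c_3(\sI+\sS)(m^\flat)$.} We have $c_3\ls\eta/\phi$. So \eqref{flat} bounds the sum over $h$ by
\[
\tau W^{1/2}\lambda^{5/3}\,\eta\,\phi^{1/3}\big(\theta^{1/3}+(\lambda\theta)^{-1/3}\big).
\]
The total is $\ls\tau P^{5/3}\eta$, and \eqref{eta.bound} applies.

\emph{The term $c_3(\sI+\sS)(m^\sharp_1)$.} By \eqref{I.sharp}, \eqref{S.sharp} and $\theta\gs1/\lambda$, the sum over $h$ is
\[
\ls\eta\,W^{1/2}\big(\lambda\tau^{1/2}+\lambda^{3/2}\tau^{3/4}\big).
\]
There are $O(\log^22\lambda)$ pairs $(\theta,\phi)$. Since $\tau^{1/2}\leq w/P$, the total is
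\[
\ls P\tau^{1/2}\,\eta L^2\big(1+P^{1/2}\tau^{1/4}\big)\ls P\tau^{1/2}\,L^{7/3}w^{-1/6}\ls P\tau^{1/2}.\qedhere
\]
\end{proof}

\section{Conclusion of the proof}\label{sec.conclusion}

\begin{proof}[Proof of Theorem \ref{apriori}]
We first improve the bootstrap assumption \eqref{bootstrap}. Cut $J$ each time $V$ has moved by $Z/4$ from its value at the previous cut. Let $N$ be the number of complete pieces. On each piece, \eqref{tilde} shows that $\tilde V$ stays within $\eta$ of its initial value. So Proposition \ref{impulse.prop} applies on it, with $|\cA|\leq Z/16$. Summing over the complete pieces, and using Propositions \ref{K3.prop} and \ref{sum.prop}, we get
\[
N\frac Z4\leq N\frac Z8+CP\tau^{1/2}.
\]
If an interval $(t',t'']$ contains $\nu$ cuts, then $|V(t'')-V(t')|\leq(\nu+2)Z/4$. Therefore
\[
\Var_Z(V;J)\leq\frac{NZ}4\leq2CP\tau^{1/2}\leq\frac{2C}{C_2}P\kappa=\frac{2C}{C_2}\min\{w,P/L\}.
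\]
The constant $C$ is independent of $C_2$. Taking $C_2=1+32C$, we obtain the bound of the theorem for $(J,w)$.

It remains to remove the assumption. The solution is regular on $[0,t_*]$, so $|V'|\leq M_*$ for all characteristics, for some finite $M_*$. Let $\Delta=1/(16M_*)$. Suppose that the theorem holds for all adapted pairs of length at most $\tau_0$; this is trivial for $\tau_0=0$. Let $(J',w')$ be adapted, with $|J'|\leq\tau_0+\Delta$. Choose a subinterval $J''$ of length $\min\{|J'|,\tau_0\}$ containing a point where $V_0=w'$. Then
\[
\Var_{Z(w')}(V;J')\leq\Var_{Z(w')}(V;J'')+M_*\Delta\leq w'/8 .
\]
So \eqref{bootstrap} holds for all $\tau\leq\tau_0+\Delta$, and the theorem follows for these lengths. Finitely many steps complete the proof.
\end{proof}

\begin{proposition}\label{final.prop}
If $T_*<\infty$ and \eqref{f.bounded} holds, then $\|f(t)\|_6$ is bounded on $[0,T_*)$.
\end{proposition}

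\begin{proof}
Suppose not. The function $\|f(t)\|_6$ is continuous. For large $i$, let $t_i<T_*$ be the first time at which it equals $2^{6i}$. We apply Theorem \ref{apriori} with $t_*=t_i$ and $P=2^i$. We claim that there is $c>0$ such that
\begin{equation}\label{doubling}
t_i-t_{i-1}\geq\frac cL=\frac c{i\log2}\qquad\text{for all large }i .
\end{equation}
Assume that $t_i-t_{i-1}<c/L$, and put $c_0=\frac12\bar f^{-1/6}$. If $p_0\leq c_0P$, then $p_0^6f\leq(P/2)^6$. Consider next a characteristic with $V_0(t_i)\geq c_0P$.

Take an interval of length at most $(C_2L)^{-2}$ on which $V_0$ attains a value $w\geq c_0P/2$. By Theorem \ref{apriori}, the oscillation of $V_0$ on it is at most $P/L+Z(w)\ls w/L$. At most $1+cC_2^2L$ such intervals cover $[t_{i-1},t_i]$. Proceeding backward from $t_i$, we conclude for small $c$ and large $i$ that
\[
V_0(s)\geq\tfrac9{10}V_0(t_i)\qquad\text{for }s\in[t_{i-1},t_i].
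\]
At these energies, \eqref{Q.point} and $b>3$ give $V_0^6\,Q^+\ls P^6$. Integrating along the characteristic,
\[
V_0(t_i)^6f(t_i,X(t_i),V(t_i))\leq\Big(\frac{10}9\Big)^6\Big(\Big(\frac P2\Big)^6+\frac{Cc}LP^6\Big)\leq\frac{P^6}2 .
\]
Thus $\|f(t_i)\|_6\leq P^6/2$, contrary to the definition of $t_i$. This proves \eqref{doubling}. Since $\sum1/i$ diverges, \eqref{doubling} contradicts $T_*<\infty$.
\end{proof}

Theorem \ref{main.theorem} follows from Propositions \ref{local.prop}, \ref{criterion} and \ref{final.prop}. For fermions, Proposition \ref{local.prop} provides a solution with $f\leq1$ on $[0,T_*)$. Hence $T_*=\infty$, which is Theorem \ref{main.theorem.0}.

\end{document}
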